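\documentclass{IEEEtran}
\usepackage{cite}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\F}{\mathcal{F}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Networks from permutation systems: construction and uncomputability of capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a function computation problem over a directed acyclic network, each terminal wants a function of the symbols observed at independent sources. We show that no algorithm can approximate the capacity of such a network to a prescribed accuracy. The proof turns a system of equations in unknown permutation matrices into a network with binary sources, one bottleneck, and demands of degree at most two. If the equations have a solution, the network has a zero-error code of rate one. If they have no approximate solution, its capacity is below one, even when a vanishing probability of error is allowed. The undecidability theorem behind the refutation of the Aldous--Lyons conjecture then gives the result. The same construction shows that the capacity region of the deterministic interference channel with many users is uncomputable. Thus finite memoryless networks have no general capacity formula that can be evaluated.
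\end{abstract}

\begin{IEEEkeywords}
function computation, network coding, sum-networks, interference channel, computability
\end{IEEEkeywords}

\section{Introduction}
Sensor networks and distributed learning systems move data in order to compute with it. A standard model for them is a directed acyclic network of noiseless links, in which source nodes observe independent symbols and terminal nodes ask for functions of those symbols. The capacity of the network is the largest number of function evaluations that can be delivered per use of its links. This quantity is a limit over all block lengths, so its definition does not say how to find it. The purpose of a coding theorem is to replace the limit by something that can be evaluated.

Such theorems are known in several important cases. They include distributed compression \cite{SW73}, the modulo-two sum of symmetric binary sources \cite{KM79}, multicast \cite{ACLY00}, and function computation over trees \cite{AFKZ11}. For general networks with one terminal there are cut-set bounds and their refinements \cite{AFKZ11,GYYL19}, whose tightness is still being studied \cite{XG26}. Reference \cite{SJ20} considers a single transmitter that serves receivers with different demands and side information. Channel coding is in a similar state. The capacity region is known for a class of deterministic interference channels with two users \cite{EC82}, but not for its extension to three or more users \cite{BE11}.

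Behind these problems is the question of whether a general solution can exist. A search through all codes produces lower bounds that converge to the capacity. The capacity is therefore computable exactly when some algorithm also produces upper bounds that converge to it. Csisz\'ar and K\"orner \cite{CK11} make computability the goal of a coding theorem, and K\"orner \cite{Kor87} lists the meaning and existence of single-letter solutions as an open problem. For network coding, the existence of an algorithm for the capacity is asked in \cite{CDFZ06}. Undecidability is known for several exact questions about networks \cite{Li23,KY22,Yas25}. To our knowledge, no classical memoryless model with finite alphabets was known to have a capacity that cannot be approximated.

Our construction resembles that of sum-networks by Tripathy and Ramamoorthy \cite{TR18}. They build a network of bottleneck edges and direct edges from an incidence matrix. The sums demanded at the terminals force the bottlenecks to carry certain partial sums, whatever code is used. A bound on the capacity is then read off from the rank of those partial sums over the underlying field.

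We borrow the use of a demanded sum to constrain a bottleneck. In our networks such a sum again forces the bottleneck to carry partial sums, but the code is free to choose which symbols are added together. The remaining demands become rank conditions on this choice. They force the matrices that describe it to be close to permutation matrices and to satisfy any equations that we prescribe. Deciding whether such equations can be satisfied is as hard as the halting problem, even with a gap, by a theorem of Bowen, Chapman, Lubotzky and Vidick \cite{BCLV24,BCV24}. It follows that the capacity is uncomputable.

Section \ref{sec:related} reviews related results and lists our contributions. Section \ref{sec:setup} gives the model and the tools that we quote. The networks are constructed in Section \ref{sec:constr}. Section \ref{sec:upper} bounds their capacity from above, and Section \ref{sec:codes} gives codes for them. The uncomputability theorems are derived in Section \ref{sec:discussion}, and Section \ref{sec:conclusion} lists open questions.

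\section{Background, Related Work and Summary of Contributions}\label{sec:related}
Li \cite{Li23} proved that it is undecidable whether a network coding instance has an exact solution over some alphabet. K\"uhne and Yashfe \cite{KY22} proved undecidability for the entropic representability of matroids. Yashfe \cite{Yas25} did the same for membership in the closure of the entropic cone, an object that is tied to capacity regions by \cite{CG08}. These results leave approximation open, since even the equality of two computable real numbers is undecidable. Uncomputable capacities are known for channels with memory \cite{EP18,BSP20}. Reference \cite{LALS20} obtains undecidability for multiple access channels whose senders share entanglement. Our models have neither memory nor entanglement.

We rely on two deep results. One is the theorem of \cite{BCLV24,BCV24}, which strengthens $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY20}. The other is the entropy form of Marton's conjecture, proved by Gowers, Green, Manners and Tao \cite{GGMT25}. We also borrow several smaller devices. Polynomial equations are encoded in networks in \cite{DFZ08}. The use of extra messages to merge several links into one broadcast comes from \cite{ESG10}. The concavity used in Lemma \ref{lem:rigid} is familiar from the analysis of codes on erasure channels \cite{AKB04}. The step in that lemma that reveals a few random coordinates is the pinning method of \cite{Mon08,ACGM20}.

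\subsection{Summary of contributions}
\begin{itemize}
\item We give a converse, valid for all nonlinear codes and all block lengths, that extracts permutation matrices from any code whose rate is close to one.
\item We show that neither the zero-error nor the vanishing-error computation capacity can be approximated by an algorithm (Theorem \ref{thm:main}). This holds with independent uniform bits as sources, a single bottleneck, and demands of degree at most two over $GF(2)$.
\item We show that the weighted sum capacity of a deterministic interference channel cannot be approximated by an algorithm (Theorem \ref{thm:ic}). This holds even when only one transmitter causes interference.
\end{itemize}
Our networks need some quadratic demands. We do not settle the question for multiple unicast networks or for sum-networks.

\section{Problem formulation and Preliminaries}\label{sec:setup}
Throughout, $\F=GF(2)$ and logarithms have base two. A \emph{network} is a finite directed acyclic graph, possibly with parallel edges, with designated sources and terminals. Each source observes one uniform bit per time step, and all these bits are independent. Each terminal demands a fixed function of the bits observed in one time step. A function that is applied to a block of $m$ time steps acts on each step separately.

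In an $(m,n)$ code, each source observes $m$ bits and each edge carries $n$ bits. The contents of an edge are an arbitrary function of what is observed at, or sent to, its tail. Each terminal estimates the $m$ values of its demand from its incoming edges. The code errs if any estimate is wrong.

\begin{definition}
The \emph{zero-error capacity} $C_0$ is the supremum of $m/n$ over all codes that never err. The \emph{vanishing-error capacity} $C$ is the limit, as $\eps$ decreases to $0$, of the supremum of $m/n$ over codes with error probability at most $\eps$.
\end{definition}
Clearly $C_0\le C$.

We now state the results that we quote. For random variables $Y,Y'$ in $\F^k$, the Ruzsa distance is the nonnegative number
\[
d[Y;Y']=H(\tilde Y+\tilde Y')-\tfrac12H(Y)-\tfrac12H(Y'),
\]
where $\tilde Y,\tilde Y'$ are independent and have the distributions of $Y,Y'$. We write $U_V$ for a uniform element of a subspace $V$.

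\begin{theorem}[\cite{GGMT25}]\label{thm:pfr}
Let $Y,Y'$ be jointly distributed in $\F^k$.
\begin{enumerate}
\item[(a)] There is a subspace $V$ with $d[Y;U_V]\le 11\,d[Y;Y']$.
\item[(b)] Let $Z=Y+Y'$. The average of $d[(Y|Z=z);(Y'|Z=z)]$ over the values $z$ of $Z$ is at most
\[
3I(Y;Y')+2H(Z)-H(Y)-H(Y').
\]
\end{enumerate}
\end{theorem}
Part (b) is the entropic Balog--Szemer\'edi--Gowers lemma, which originates in \cite{Tao10}. The next statement is a consequence of Marton's transportation inequality.

\begin{theorem}[\cite{Mar86}]\label{thm:marton}
Let $Y\in\F^k$ have entropy $k-\kappa$. Suppose that $\phi:\F^k\to\mathbb{R}$ changes by at most one when one bit of its argument is flipped. Then $\Ex\,\phi(Y)$ is within $\sqrt{k\kappa}$ of the mean of $\phi$ under the uniform distribution.
\end{theorem}

Let $\Omega$ be a finite set of words in the free group on a finite set $\Gamma$, and let $\calA$ be a family of subsets of $\Omega$. Given an action of the free group on a finite set, call a point \emph{accepted} if the set of words in $\Omega$ that fix it belongs to $\calA$.

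\begin{theorem}[\cite{BCLV24,BCV24}]\label{thm:al}
There is an algorithm that maps a Turing machine to a triple $(\Gamma,\Omega,\calA)$ with the following properties. If the machine halts, then there is an action on a nonempty finite set in which every point is accepted. If it does not halt, then there is a $\lambda>0$ such that, in every action on a nonempty finite set, at least a fraction $\lambda$ of the points are not accepted.
\end{theorem}
In the language of \cite{BCLV24}, the subgroup test of the machine has a perfect finitely described strategy in the first case, and has sofic value less than one in the second. We have merged the challenges of the test into a single one.

We convert this theorem into a statement about matrices. Let $E=\diag(I_m,0)$ be of size $2m\times2m$. All ranks are taken over $\F$.

\begin{definition}
A \emph{permutation system} is a finite set $\calP$ of polynomials over $\F$ in noncommuting symbols $a_1,\dots,a_J,e$ such that, for each $j$, some polynomial $a_{j'}a_j+1$ belongs to $\calP$. For $2m\times2m$ matrices $A_1,\dots,A_J$, let $p(A)$ be the result of substituting $A_j$ for $a_j$ and $E$ for $e$ in $p$.

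The system is \emph{solvable} if there are $m\ge1$ and permutation matrices $\Pi_j$ with $p(\Pi)=0$ for all $p\in\calP$. It is \emph{nearly solvable} if, for every $\delta>0$, there are $m\ge1$ and permutation matrices $\Pi_j$ with $\rank p(\Pi)\le\delta m$ for all $p\in\calP$.
\end{definition}

We will use the following fact. If a matrix has rank $\rho$ and at most $L$ ones in each row, then it has at most $L\rho$ nonzero columns. Indeed, every nonzero column has a one in some row of a fixed row basis.

\begin{proposition}\label{prop:system}
There is an algorithm that maps a Turing machine to a permutation system that is solvable if the machine halts, and is not nearly solvable otherwise.
\end{proposition}
\begin{IEEEproof}
A \emph{partial permutation matrix} is a $(0,1)$-matrix with at most one $1$ in each row and each column. We first write equations in $m\times m$ matrices of this kind. Take $(\Gamma,\Omega,\calA)$ from Theorem \ref{thm:al}. The unknowns are $b_g$ and $b_{g^{-1}}$ for $g\in\Gamma$, and $f_{w,0},\dots,f_{w,3}$ for $w\in\Omega$. Let $b_w$ be the product of the $b$'s along the word $w$. The equations are
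\begin{gather}
b_{g^{-1}}b_g=1,\qquad f_{w,i}^2=f_{w,i},\label{eq:s1}\\
f_{w,0}+f_{w,1}+f_{w,2}+f_{w,3}=1,\label{eq:s2}\\
b_wf_{w,0}=f_{w,0},\quad f_{w,i}\,b_wf_{w,i}=0\ \ (i=1,2,3),\label{eq:s3}\\
\prod_{w\in B}f_{w,0}\prod_{w\in\Omega\setminus B}(1+f_{w,0})=0\quad(B\notin\calA),\label{eq:s4}
\end{gather}
where $B$ ranges over subsets of $\Omega$ and each product is taken in a fixed order.

Suppose that an action on $m$ points accepts every point. Let the $b$'s be the matrices of the action. Let $f_{w,0}$ be the diagonal indicator matrix of the fixed points of $w$. Color the nontrivial cycles of $w$ properly with three colors, and let $f_{w,1},f_{w,2},f_{w,3}$ indicate the color classes. Then all the equations hold.

Conversely, suppose that the two sides of each equation differ by a matrix of rank at most $\delta m$. Each difference is a sum of a bounded number of partial permutation matrices. By the fact above, each equation therefore holds at all but $O(\delta m)$ of the standard basis vectors, which we call points.

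By \eqref{eq:s1}, we can change $O(\delta m)$ columns of $b_g$ and $b_{g^{-1}}$ so that they become mutually inverse permutation matrices. If $f_{w,i}$ maps a point $x$ to a point $x'$ and \eqref{eq:s1} holds at $x$, then $f_{w,i}$ also maps $x'$ to $x'$, and so $x=x'$. Hence we can make every $f_{w,i}$ diagonal by changing $O(\delta m)$ columns. These changes add $O(\delta m)$ to each rank, so the equations still hold at all but $O(\delta m)$ points.

Let $x$ be a point at which they all hold. If $f_{w,0}x=x$, then $b_wx=x$ by \eqref{eq:s3}. Otherwise \eqref{eq:s2} gives an $i\ge1$ with $f_{w,i}x=x$, and then \eqref{eq:s3} gives $b_wx\ne x$. Thus $w$ fixes $x$ exactly when $f_{w,0}x=x$, and $x$ is accepted by \eqref{eq:s4}. If the machine does not halt, this is impossible for small $\delta$.

Finally, the partial permutation matrices are exactly the upper left $m\times m$ blocks of $2m\times2m$ permutation matrices. Indeed, any such matrix $b$ is the upper left block of
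\[
\begin{bmatrix} b & I+bb^T\\ I+b^Tb & b^T\end{bmatrix}.
\]
Replace the constant $1$ in \eqref{eq:s1}--\eqref{eq:s4} by $e$. Replace each unknown by $eae$, where $a$ is a new symbol for that unknown. For each such $a$, add a symbol $a'$ and the polynomials $a'a+1$ and $aa'+1$. This is the required system.
\end{IEEEproof}

\section{Construction of a family of networks}\label{sec:constr}
Fix a permutation system $\calP$. Let $\calW$ be the set of all suffixes of the monomials in $\calP$, including the empty word $\emptyset$. We describe the bits observed in one time step, and mark some of them as \emph{base} bits. We also list functions of these bits, called \emph{checks}, each with an integer \emph{allowance}. A rate-one code will have to describe the value of each check within its allowance.

\begin{enumerate}
\item \textit{Units.} A unit consists of the following pairs of bits. The base pairs are $x_\emptyset$ and $z_1,\dots,z_J$. The other pairs are $y_1,\dots,y_J$ and one pair $x_u$ for every $u\in\calW$ that begins with some $a_j$. For a word $eu\in\calW$, we define $x_{eu}$ to be $x_u$ with its second bit replaced by zero. Over $m$ time steps a pair gives a vector in $\F^{2m}$, with the first bits listed first, so that $x_{eu}=Ex_u$. The checks of a unit are
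\begin{align}
&(x_u)_{u\in\calW},\label{eq:u1}\\
&(z_j,\,y_j) &&\text{for } 1\le j\le J,\label{eq:u2}\\
&(x_u+z_j,\ x_{a_ju}+y_j) &&\text{for } a_ju\in\calW,\label{eq:u3}\\
&\textstyle\sum_{u\in p}x_u &&\text{for } p\in\calP.\label{eq:u4}
\end{align}
The last sum runs over the monomials of $p$. The checks \eqref{eq:u1}--\eqref{eq:u3} have allowance $2$, and the checks \eqref{eq:u4} have allowance $0$.

\item \textit{Letters.} Let $\xi$ consist of four units, labeled by superscripts $00,01,10,11$. It has $r_1=8(J+1)$ base bits. Let $\xi'$ consist of four more units. Let $\sigma,\tau\in\F^2$ be two further base pairs, called selectors. A letter is $X=(\xi,\xi',\sigma,\tau)$. We write $N$ for its length and $r=2r_1+4$ for its number of base bits. The map $\beta$ extracts the base bits of its argument. We impose \eqref{eq:u1}--\eqref{eq:u4} on each unit of $\xi$.

\item \textit{Sum checks.} We add the three checks
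\begin{equation}\label{eq:sum}
\xi,\qquad \xi',\qquad \xi+\xi',
\end{equation}
each with allowance $r_1$.

\item \textit{Selector checks.} Fix $j$. At each position $i$ of a pair, the four units of $\xi$ give a $2\times2$ array of $z_j$-bits and a $2\times2$ array of $y_j$-bits. Let $\mu_j$ list, for both positions $i$, the bits
\begin{equation}\label{eq:sel}
z_j^{\sigma[i]\,0}[i],\quad z_j^{\sigma[i]\,1}[i],\quad y_j^{0\,\tau[i]}[i],\quad y_j^{1\,\tau[i]}[i].
\end{equation}
These are row $\sigma[i]$ of the first array and column $\tau[i]$ of the second. We add the check $(\sigma,\tau,\mu_j)$, which has $12$ bits, with allowance $10$. For fixed selectors, $\mu_j$ is a linear function of $\xi$, which we denote by $\mu_j^{\sigma,\tau}$.
\end{enumerate}

Number the checks $g_1,\dots,g_K$. Let $g_k$ have $l_k$ output bits and allowance $c_k$, so that $c_k\le l_k$. The selector checks have degree two and all other checks are linear. The network $\calN(\calP)$ is assembled as follows.

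\begin{enumerate}\setcounter{enumi}{4}
\item \textit{Sources.} There is one source for each bit of $X$. For each $k$ there are $c_k$ further sources, whose bits form the \emph{pad} $P_k$.
\item \textit{Bottleneck.} Two intermediate nodes are joined by
\[
R=N-r+c_1+\dots+c_K
\]
parallel edges. Every source has one edge to the tail of this bottleneck. Its head has $R$ parallel edges to every terminal.
\item \textit{Terminals and direct edges.} Terminal $T_0$ has a direct edge from each base source and demands all the source bits. For $1\le k\le K$, terminal $T_k$ has a direct edge from each source of $P_k$ and demands $g_k(X)$.
\end{enumerate}

\begin{example}\label{eg:f4}
Let $\calP=\{a_1a_2+1,\ a_2a_1+1,\ a_1+a_2+1\}$. Then $\calW=\{\emptyset,a_1,a_2,a_1a_2,a_2a_1\}$, a unit has nine pairs, $N=148$ and $r=52$. The equations are satisfied by the invertible matrices
\[
A_1=\begin{bmatrix}0&1\\1&1\end{bmatrix},\qquad A_2=\begin{bmatrix}1&1\\1&0\end{bmatrix}.
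\]
For permutation matrices, however, every column of $\Pi_1+\Pi_2+I$ has odd weight and every row has weight at most three. The rank of this matrix is at least $2m/3$, so $\calP$ is not nearly solvable. The selector checks are what allows the network to detect the difference.
\end{example}

\section{Upper bound on the computation capacity}\label{sec:upper}
We show that a code of rate close to one yields a near solution of $\calP$. The first lemma recognizes permutation matrices by the rank of a random selection of rows. The second treats linear codes, and the third reduces arbitrary codes to linear ones. Constants hidden in $O(\cdot)$ depend only on $\calP$.

\begin{lemma}\label{lem:rigid}
Let $A$ be an invertible $\ell\times\ell$ matrix over $\F$. Select each standard basis vector of $\F^\ell$ with probability $s$ and each row of $A$ with probability $t$, all independently. Let $\Sigma$ be the span of the selected vectors, and put $F(s,t)=\Ex[\dim\Sigma]/\ell$. Then $F(\frac12,\frac12)\ge\frac34$. If $F(\frac12,\frac12)\le\frac34+\eps$ with $\eps>0$, then some permutation matrix $\Pi$ satisfies
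\[
\rank(A+\Pi)\le32\,\eps^{1/3}\ell.
\]
\end{lemma}
\begin{IEEEproof}
Denote the basis vectors by $v_1,\dots,v_\ell$ and the rows by $w_1,\dots,w_\ell$. Take two members $v,w$ of this list of $2\ell$ vectors, and let $\Sigma'$ be the span of the selected members other than these two. The second difference
\[
\dim\langle\Sigma',v,w\rangle-\dim\langle\Sigma',v\rangle-\dim\langle\Sigma',w\rangle+\dim\Sigma'
\]
equals $-1$ if $v$ and $w$ give the same nonzero element of $\F^\ell/\Sigma'$, and equals $0$ otherwise. Let $\theta(v,w)$ be the probability of the first case. The mean of $\dim\Sigma$ is affine in the selection probability of each single member. Therefore
\begin{equation}\label{eq:deriv}
\begin{aligned}
-\ell\,\partial_s\partial_tF&=\textstyle\sum_{i,j}\theta(v_i,w_j),\\
-\ell\,\partial_s^2F&=\textstyle\sum_{i\ne i'}\theta(v_i,v_{i'}),
\end{aligned}
\end{equation}
and similarly for $\partial_t^2F$.

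Put $G(s,t)=F(s,t)-(s+t-st)$. By \eqref{eq:deriv}, $G$ is concave in each variable separately. It vanishes on the boundary of the unit square, because the $v_i$ form a basis and so do the $w_j$. Hence $G\ge0$, which is the first claim. A nonnegative concave function on $[0,1]$ is at most twice its value at $\frac12$. Under the hypothesis of the second claim we thus have $0\le G\le4\eps$ everywhere.

Let $\eta=\eps^{1/3}$. We may assume $\eta\le\frac14$, since otherwise the claim is trivial. Choose $(s,t)$ uniformly from $[\eta,2\eta]^2$. Integrating over this square shows that the mean of $-\partial_s\partial_tF=1-\partial_s\partial_tG$ is at least $1-8\eps/\eta^2=1-8\eta$. By concavity,
\[
\partial_sG(\eta,t)\le\frac{4\eps}{\eta},\qquad
-\partial_sG(2\eta,t)\le\frac{4\eps}{1-2\eta}\le\frac{4\eps}{\eta}.
\]
So the mean of $-\partial_s^2F$ is at most $8\eps/\eta^2=8\eta$. The same holds for $-\partial_t^2F$.

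For each nonzero class $\gamma\in\F^\ell/\Sigma$, let $p_\gamma$ be the number of $v_i$ in it and $q_\gamma$ the number of $w_j$ in it. Two members lie in the same nonzero class exactly when neither is selected and the event that defines $\theta$ occurs. Since $(1-s)(1-t)\ge1-4\eta$, we obtain
\begin{align*}
\Ex\textstyle\sum_\gamma p_\gamma q_\gamma&\ge(1-12\eta)\ell,\\
\Ex\textstyle\sum_\gamma\big[p_\gamma(p_\gamma-1)+q_\gamma(q_\gamma-1)\big]&\le16\eta\ell.
\end{align*}
Let $\nu$ be the number of classes with $p_\gamma q_\gamma>0$. For integers $p,q\ge1$ we have $pq\le1+p(p-1)+q(q-1)$. It follows that $\Ex\,\nu\ge(1-28\eta)\ell$. Also $\Ex\dim\Sigma\le4\eta\ell$. Hence some outcome has $\dim\Sigma+\ell-\nu\le32\eta\ell$.

For this outcome, match one $w_j$ with one $v_i$ in each of the $\nu$ classes. Extend the matching to a bijection, and let row $j$ of $\Pi$ be the partner of $w_j$. All but at most $\ell-\nu$ rows of $A+\Pi$ lie in $\Sigma$, which gives the bound.
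\end{IEEEproof}

\begin{definition}
A linear subspace $V$ of the possible values of $\xi$ over $m$ time steps is \emph{$\delta$-good} if
\begin{itemize}
\item $\dim\beta(V)\ge(r_1-\delta)m$;
\item $\dim g_k(V)\le(c_k+\delta)m$ for each of the checks \eqref{eq:u1}--\eqref{eq:u4} on the four units;
\item $\Ex\dim\mu_j^{\sigma,\tau}(V)\le(6+\delta)m$ for each $j$, where $\sigma,\tau\in\F^{2m}$ are independent and uniform.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:linear}
If there is a $\delta$-good subspace for every $\delta>0$, then $\calP$ is nearly solvable.
\end{lemma}
\begin{IEEEproof}
Let $V$ be $\delta$-good, with $\delta\le1$. Pass to a subspace on which $\beta$ is injective and has the same image. Then add at most $\delta m$ dimensions so that $\beta$ becomes a bijection onto $\F^{r_1m}$. The resulting space is $2\delta$-good. On it, every pair is a linear function of the base bits, and the base bits are unconstrained.

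For linear maps, write $\Phi\approx\Psi$ if $\rank(\Phi+\Psi)=O(\delta m)$. We use the following observation. Suppose that $\Phi$ maps onto $\F^{2m}$ and that the joint map $(\Phi,\Psi)$ has rank at most $2m+O(\delta m)$. Then $\Psi$ has rank $O(\delta m)$ on the kernel of $\Phi$, so $\Psi\approx\Lambda\Phi$ for some matrix $\Lambda$.

Fix one unit. By \eqref{eq:u1} and \eqref{eq:u2}, there are matrices $L_u$ and $A_j$ with
\[
x_u\approx L_ux_\emptyset,\qquad y_j\approx A_jz_j,
\]
where we may take $L_\emptyset=I$ and $L_{eu}=EL_u$. The map $L_ux_\emptyset+z_j$ is onto. So \eqref{eq:u3} gives a matrix $\Lambda$ with
\[
L_{a_ju}x_\emptyset+A_jz_j\approx\Lambda(L_ux_\emptyset+z_j).
\]
Setting $x_\emptyset=0$ shows that $\Lambda\approx A_j$. Setting $z_j=0$ then shows that $L_{a_ju}\approx A_jL_u$. By induction on length, $L_u\approx u(A)$ for all $u\in\calW$. Now \eqref{eq:u4} gives
\begin{equation}\label{eq:pA}
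p(A)\approx0\quad\text{for all }p\in\calP.
\end{equation}
In particular $A_{j'}A_j\approx I$ for some $j'$. After a change of rank $O(\delta m)$, we may assume that every $A_j$ is invertible. Do this in all four units.

Consider $\mu_j^{\sigma,\tau}$. From the unit with superscript $\alpha\gamma$, it reads $z_j$ at the positions where $\sigma[i]=\alpha$, and $y_j$ at the positions where $\tau[i]=\gamma$. These two sets of positions are independent and uniformly random. The four units have disjoint base bits. Up to $O(\delta m)$, the mean rank of $\mu_j^{\sigma,\tau}$ is therefore a sum of four terms $2mF(\frac12,\frac12)$, one for the matrix $A_j$ of each unit.

By Lemma \ref{lem:rigid}, each term is at least $3m/2$. Their sum is at most $6m+O(\delta m)$, so each has $F(\frac12,\frac12)\le\frac34+O(\delta)$. The same lemma gives permutation matrices $\Pi_j$ with $\rank(A_j+\Pi_j)=O(\delta^{1/3}m)$ in the first unit. By \eqref{eq:pA}, we have $\rank p(\Pi)=O(\delta^{1/3}m)$ for all $p\in\calP$.
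\end{IEEEproof}

The next lemma is where the sum $\xi+\xi'$ is used. Its role is that of the lemma in \cite{TR18} that identifies the partial sums on a bottleneck. Here the partial sums are the linear forms that vanish on a subspace chosen by the code.

\begin{lemma}\label{lem:linearize}
Let $X$ be a random block of $m$ letters with an arbitrary distribution, and let $M$ be a random variable with finitely many values. Suppose that $0<\eps\le1$ and
\begin{equation}\label{eq:ent}
\begin{aligned}
H(\beta(X)\,|\,M)&\ge(r-\eps)m,\\
H(g_k(X)\,|\,M)&\le(c_k+\eps)m\quad(1\le k\le K).
\end{aligned}
\end{equation}
Then there is an $O(\sqrt\eps)$-good subspace, of some block length.
\end{lemma}
\begin{IEEEproof}
The selectors have $4m$ bits in all, so
\begin{equation}\label{eq:e1}
H(\xi,\xi'|M)\ge H(\beta(\xi),\beta(\xi')|M)\ge(2r_1-\eps)m.
\end{equation}
By the checks \eqref{eq:sum}, we have $H(\xi,\xi'|M)\le2(r_1+\eps)m$. Since $H(X|M)\ge(r-\eps)m$, this gives
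\begin{equation}\label{eq:e2}
H(\sigma,\tau\,|\,\xi,\xi',M)\ge(4-3\eps)m.
\end{equation}

Put $W=(M,\xi+\xi')$. Apply Theorem \ref{thm:pfr}(b) for each value of $M$. The average of $d[(\xi|W=w);(\xi'|W=w)]$ is at most
\[
2H(\xi|M)+2H(\xi'|M)+2H(\xi+\xi'|M)-3H(\xi,\xi'|M),
\]
and this is at most $9\eps m$ by \eqref{eq:sum} and \eqref{eq:e1}. By Theorem \ref{thm:pfr}(a), there are subspaces $V_w$ for which $d[(\xi|W=w);U_{V_w}]$ has average at most $99\eps m$.

Let $Q$ be the coset $\xi+V_W$, and define the nonnegative numbers
\[
\Delta_1=H(Q|W),\qquad \Delta_2=\Ex\dim V_W-H(\xi|Q,W).
\]
For any $Y$ and $V$, the entropy of $Y+U_V$ with independent summands is $\dim V$ plus the entropy of the coset of $Y$. Hence the average distance above equals $(\Delta_1+\Delta_2)/2$, and so $\Delta_1+\Delta_2\le198\eps m$.

We first bound the base dimension. The variables $\beta(\xi)$ and $\xi+\xi'$ together determine $\beta(\xi')$. By \eqref{eq:e1} and \eqref{eq:sum}, it follows that $H(\beta(\xi)|W)\ge(r_1-2\eps)m$. On the other hand, $H(\beta(\xi)|W)\le\Delta_1+\Ex\dim\beta(V_W)$. Thus
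\begin{equation}\label{eq:e3}
\Ex\dim\beta(V_W)\ge(r_1-200\eps)m.
\end{equation}

Next let $\Phi$ be a linear function of $\xi$, which may depend on the selectors. By \eqref{eq:e2}, we have $I(\xi;\sigma,\tau\,|\,Q,W)\le3\eps m$. Once $Q$ and $\Phi(\xi)$ are known, $\xi$ lies in a known coset of $V_W\cap\ker\Phi$. Therefore
\begin{multline*}
\Ex\dim V_W-\Delta_2-3\eps m\le H(\xi|Q,W,\sigma,\tau)\\
\le H(\Phi(\xi)|M,\sigma,\tau)+\Ex\dim(V_W\cap\ker\Phi).
\end{multline*}
Rearranging gives
\begin{equation}\label{eq:e4}
\Ex\dim\Phi(V_W)\le H(\Phi(\xi)|M,\sigma,\tau)+201\eps m.
\end{equation}
For the checks \eqref{eq:u1}--\eqref{eq:u4}, the right side is at most $(c_k+202\eps)m$. For a selector check, \eqref{eq:ent} and \eqref{eq:e2} give $H(\mu_j|M,\sigma,\tau)\le(6+4\eps)m$. So
\begin{equation}\label{eq:e5}
\Ex\dim\mu_j^{\sigma,\tau}(V_W)\le(6+205\eps)m.
\end{equation}

In \eqref{eq:e5} the selectors have their actual distribution given $W$. By \eqref{eq:e2}, the entropy of that distribution falls short of $4m$ by at most $3\eps m$ on average. Flipping one selector bit replaces two of the linear forms in $\mu_j^{\sigma,\tau}$, so it changes the dimension by at most two. By Theorem \ref{thm:marton} and Jensen's inequality, making the selectors uniform and independent of $W$ changes the left side of \eqref{eq:e5} by at most $2\sqrt{12\eps}\,m$.

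We have shown that the conditions for an $O(\sqrt\eps)$-good subspace hold on average over $W$. All the dimensions in those conditions add under direct sums of subspaces on consecutive blocks. A direct sum of copies of the $V_w$, with multiplicities nearly proportional to $\Pr(W=w)$, is therefore $O(\sqrt\eps)$-good.
\end{IEEEproof}

Lemmas \ref{lem:linear} and \ref{lem:linearize} combine to give a gap that does not depend on the block length.

\begin{corollary}\label{cor:gap}
If $\calP$ is not nearly solvable, then there is an $\eps>0$ such that \eqref{eq:ent} fails for every $m$ and every pair $(X,M)$.
\end{corollary}

\begin{theorem}\label{thm:upper}
The network $\calN(\calP)$ has $C\le1$. If $\calP$ is not nearly solvable, then $C<1$.
\end{theorem}
\begin{IEEEproof}
A source of $X$ that is not a base source has only one outgoing edge, and $T_0$ demands its bit. Fano's inequality gives $C\le1$.

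Suppose that $C=1$. For every small $\eta>0$ there is then an $(m,n)$ code with $n\le(1+\eta)m$ and error probability at most $\eta$. Let $M$ be the contents of the bottleneck, so that $H(M)\le R(1+\eta)m$. Let $P$ denote all the pads. Terminal $T_0$ sees only functions of $M$ and $\beta(X)$, and $T_k$ sees only functions of $M$ and $P_k$. By Fano's inequality,
\[
H(X,P\,|\,M,\beta(X))\le\eta'm,\quad H(g_k(X)\,|\,M,P_k)\le\eta'm,
\]
where $\eta'$ depends only on $\eta$ and $\calP$, and tends to $0$ with $\eta$. There are $N+\sum_kc_k=R+r$ sources, so
\begin{align*}
H(\beta(X)|M)&\ge H(X,P)-H(M)-\eta'm\\
&\ge(r-R\eta-\eta')m.
\end{align*}
Moreover $H(g_k(X)|M)\le H(P_k)+\eta'm=(c_k+\eta')m$. Thus \eqref{eq:ent} holds for arbitrarily small $\eps$. By Corollary \ref{cor:gap}, $\calP$ is nearly solvable.
\end{IEEEproof}

\section{Network codes for the constructed networks}\label{sec:codes}
A solution of $\calP$ tells the bottleneck which partial sums to send. Once they are known, each check can take only a few values. The index of the correct value is added to the corresponding pad.

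\begin{lemma}\label{lem:code}
Suppose that $\calP$ is solved by $2m\times2m$ permutation matrices. Then there is a subspace $\calC$ of blocks of $m$ letters such that $\beta$ maps $\calC$ bijectively onto $\F^{rm}$, and each check $g_k$ takes at most $2^{c_km}$ values on each coset of $\calC$.
\end{lemma}
\begin{IEEEproof}
Let $\Pi_1,\dots,\Pi_J$ be the solution. Define $\calC$ by leaving all base bits free and imposing
\[
y_j=\Pi_jz_j,\qquad x_u=u(\Pi)\,x_\emptyset
\]
in each of the eight units. The claim about $\beta$ is immediate.

A linear check takes the same number of values on every coset, so for those checks it suffices to consider $\calC$. There, \eqref{eq:u1} is determined by $x_\emptyset$ and \eqref{eq:u2} by $z_j$. The second component of \eqref{eq:u3} is $\Pi_j$ times the first. The check \eqref{eq:u4} equals $p(\Pi)x_\emptyset=0$. Each of $\xi$, $\xi'$ and $\xi+\xi'$ satisfies the same linear equations, and so is determined by its $r_1m$ base bits.

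For a selector check, fix a coset and one of the $2^{4m}$ values of $(\sigma,\tau)$. Suppose that $\Pi_j$ moves position $i$ to position $i'$. On the coset, the array of $y_j$-bits at $i'$ differs by a constant from the array of $z_j$-bits at $i$. The check reads one row of this array at $i$ and one column of it at $i'$. A row and a column share an entry, so together they take at most $2^3$ values. There are $2m$ positions, and hence at most $2^{4m}\cdot2^{6m}=2^{10m}$ values in all.
\end{IEEEproof}

\begin{theorem}\label{thm:lower}
If $\calP$ is solvable, then $\calN(\calP)$ has an $(m,m)$ code that never errs. Hence $C_0=C=1$.
\end{theorem}
\begin{IEEEproof}
Take $\calC$ from Lemma \ref{lem:code}. For each coset and each $k$, label the possible values of $g_k$ by distinct elements of $\F^{c_km}$. The bottleneck carries the coset of $X$, which takes $(N-r)m$ bits. For each $k$ it also carries the sum of $P_k$ and the label of $g_k(X)$. The total is $Rm$ bits. All other edges forward their input.

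Terminal $T_k$ subtracts its pad, and finds $g_k(X)$ from the label and the coset. Terminal $T_0$ finds $X$ from its coset and its base bits. It then computes every label and recovers the pads. The upper bound is in Theorem \ref{thm:upper}.
\end{IEEEproof}

\begin{example}
The network of Example \ref{eg:f4} has $C<1$ by Theorem \ref{thm:upper}. If the selector checks are left out of the construction, the resulting network has a code of rate one. To obtain it, use $A_1,A_2$ in place of permutation matrices in the two proofs above.
\end{example}

\section{Discussion and comparison with prior work}\label{sec:discussion}
We now combine the two bounds with Proposition \ref{prop:system}.

\begin{theorem}\label{thm:main}
There is an algorithm that maps a Turing machine to a network with binary sources, one bottleneck, and demands of degree at most two, such that
\begin{itemize}
\item $C_0=C=1$ if the machine halts, and
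\item $C_0\le C<1$ if it does not.
\end{itemize}
Consequently, no algorithm can take a network and a rational $\theta>0$ and always return a number within $\theta$ of $C_0$. The same is true for $C$.
\end{theorem}
\begin{IEEEproof}
The first part follows from Proposition \ref{prop:system} and Theorems \ref{thm:upper} and \ref{thm:lower}. Given an approximation algorithm, run it with $\theta=1,\frac12,\frac14,\dots$ and stop when its output is less than $1-\theta$. This procedure stops exactly when the machine does not halt. But the set of machines that do not halt is not recursively enumerable.
\end{IEEEproof}

The theorem limits every method of proving converses, and not only the known ones.

\begin{corollary}\label{cor:converse}
\begin{enumerate}
\item[(a)] Suppose that an algorithm lists, for each network, rational numbers that are valid upper bounds on $C_0$. Then there is a network with $C<1$ for which every listed bound is at least $1$.
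\item[(b)] No computable function of the network and $\theta$ bounds the block lengths $m,n$ that a zero-error code needs to reach rate $C_0-\theta$.
\end{enumerate}
\end{corollary}
\begin{IEEEproof}
If (a) failed, then a bound below $1$ would be listed for the network of Theorem \ref{thm:main} exactly when the machine does not halt. If (b) failed, then an exhaustive search would approximate $C_0$.
\end{IEEEproof}

\begin{remark}
The bottleneck of $\calN(\calP)$ can be read as a single encoder for the discrete memoryless source $(X,P,g_1(X),\dots,g_K(X))$. Each decoder observes some components of this source and reproduces some others. The proofs above show that the optimal rate, with vanishing error, is $R$ if the machine halts and is larger than $R$ otherwise. So lossless source coding with one encoder and several decoders with side information also has an uncomputable optimal rate.
\end{remark}

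The checks also define a channel. It has users $0,1,\dots,K$, each with its own independent message and its own receiver. User $0$ sends $X\in\F^N$, and user $k\ge1$ sends $X_k\in\F^{l_k}$. The outputs are
\begin{equation}\label{eq:ic}
Y_0=\beta(X),\qquad Y_k=X_k+g_k(X)\quad(1\le k\le K).
\end{equation}
This is a deterministic interference channel in which only user $0$ causes interference. As usual, its capacity region is the closure of the set of rate vectors that are achievable with vanishing average error.

\begin{theorem}\label{thm:ic}
For the system $\calP$ of Proposition \ref{prop:system}, the rate vector
\[
(r,\ l_1-c_1,\ \dots,\ l_K-c_K)
\]
belongs to the capacity region of \eqref{eq:ic} if and only if the machine halts. Consequently, no algorithm can approximate the weighted sum capacity of a given deterministic interference channel to a given accuracy.
\end{theorem}
\begin{IEEEproof}
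Suppose that the machine halts. User $0$ sends $L$ consecutive words of the space $\calC$ from Lemma \ref{lem:code}. Its receiver reads the message from the base bits, at rate $r$. The interference at receiver $k$ lies in a fixed set of size at most $2^{c_kmL}$. If $l_k=c_k$, there is nothing to prove for user $k$. Otherwise, give user $k$ a uniformly random codebook of rate $l_k-c_k-\eta$, for a small $\eta>0$. Its receiver looks for the unique codeword whose difference from the output lies in that set. By the union bound, the mean error probability is at most $2^{-\eta mL}$. Letting $L\to\infty$ and then $\eta\to0$ shows that the vector is in the region.

Conversely, suppose that the vector is in the region. By Fano's inequality, for every $\eps>0$ there is a code, of some length $m$, with
\[
H(\beta(X))\ge(r-\eps)m,\qquad I(X_k;Y_k)\ge(l_k-c_k-\eps)m.
\]
Since $X_k$ and $X$ are independent,
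\[
I(X_k;Y_k)=H(Y_k)-H(g_k(X))\le l_km-H(g_k(X)).
\]
Hence \eqref{eq:ent} holds with a constant $M$. By Corollary \ref{cor:gap} and Proposition \ref{prop:system}, the machine halts.

The region is compact, convex and closed under lowering rates. A vector outside it therefore exceeds the weighted sum capacity for some nonnegative rational weights. An approximation algorithm would let us find such weights by searching, and so enumerate the machines that do not halt.
\end{IEEEproof}

\subsection{Comparison with prior work}
The networks of \cite{TR18} are built from a known incidence matrix, and in many cases a rank computation gives their capacity exactly. Our converse has the same two steps. It first identifies the partial sums on the bottleneck and then counts dimensions. The difference is that the matrices are unknown, and no computation can decide whether suitable ones exist.

The results of \cite{Li23,KY22,Yas25} concern exact conditions, and are compatible with a sequence of computable outer bounds that converges to the capacity. Corollary \ref{cor:converse} excludes such a sequence in our setting. In particular, no effective system of cut-set bounds and information inequalities is tight for all function computation networks. Theorems \ref{thm:main} and \ref{thm:ic} likewise exclude any general single-letter formula that can be evaluated, such as one whose auxiliary variables have computable cardinality bounds. In this sense they answer the existence question of \cite{Kor87} in the negative. Unlike \cite{EP18,BSP20,LALS20}, they involve only classical, memoryless models with finite alphabets.

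\section{Conclusions and Future Work}\label{sec:conclusion}
We have described a procedure that turns equations in permutation matrices into a function computation network. A demanded sum makes every good code nearly linear, and a selection of rows and columns makes the resulting matrices nearly permutation matrices. As a consequence, neither the computation capacity of a network nor the capacity region of a deterministic interference channel can be computed.

Several questions remain. The selector checks are our only nonlinear demands, and it would be interesting to know whether linear demands suffice. For multiple unicast networks the sum checks would have to be replaced as well, so the question of \cite{CDFZ06} is still open in its original setting. The number of terminals in our networks grows with the Turing machine. Our results therefore say nothing about a fixed number of users, and in particular nothing about the interference channel with two users. We also do not know whether the capacity of some single network is an uncomputable real number.

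\end{document}
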